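\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Res}{\mathrm{Res}_{F/\mathbb{Q}}}
\newcommand{\tH}{\widetilde{H}}

\begin{document}

\title[Completed cohomology beyond the Hermitian case]{Shimura subvarieties
and the vanishing of completed cohomology beyond the Hermitian case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
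We define \emph{vanishing data} for an arithmetic group, and prove that such
a datum forces the compactly supported completed cohomology to vanish in high
degrees. Scholze and Hansen--Johansson proved the vanishing conjecture of
Calegari and Emerton for Shimura varieties of pre-abelian type. We build
vanishing data out of Shimura subvarieties, and so obtain the conjecture in a
stable range for the non-Hermitian groups $\Spin(a,b)$, $b\geq3$, and
$\Sp(a,b)$, $b\geq1$. For a quadratic form of signature $(a,b)$ the range
consists of the top $a$ degrees, whatever the rank $b\geq 3$ is. It follows
that, in any fixed degree, mod $p$ Betti numbers grow sublinearly in the
$p$-adic congruence towers of these groups once $a$ is large. Compact
quotients, and in particular quaternionic hyperbolic manifolds, are included.
\end{abstract}

\maketitle
\tableofcontents{}

\section*{Introduction}

This paper is about the mod $p$ cohomology of congruence towers of locally
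symmetric spaces which are not Hermitian. We prove statements of two kinds.
In high degrees, we prove a part of the vanishing conjecture of Calegari and
Emerton. In low degrees, we bound the growth of mod $p$ homology.

\subsection{Completed cohomology and the Calegari--Emerton conjecture}

Fix a prime $p$. Let $G\subset\mathrm{GL}_{M}$ be a simply connected
semisimple group over $\Q$, none of whose $\Q$-simple factors has compact
real points. We write $X=G(\R)/K_{\infty}$ for its symmetric space and $D$
for the dimension of $X$. Let $\Gamma\subset G(\Q)\cap\mathrm{GL}_{M}(\Z)$ be
a neat congruence subgroup, and $\Gamma_{k}\subset\Gamma$ the kernel of
reduction modulo $p^{k}$. Put $Y_{k}=\Gamma_{k}\backslash X$ and
\[
\tH^{i}=\varinjlim_{k}H^{i}(Y_{k},\Fp),\qquad
\tH_{c}^{i}=\varinjlim_{k}H_{c}^{i}(Y_{k},\Fp),\qquad
\tH_{i}=\varprojlim_{k}H_{i}(Y_{k},\Fp).
\]
Let $l_{0}$ be the difference of the absolute ranks of $G$ and $K_{\infty}$,
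and put $q_{0}=(D-l_{0})/2$. The following is the vanishing part of the
conjectures in \cite{CE12}, in the form studied in \cite{HJ}.

\begin{conjecture}[Calegari--Emerton]\label{conj:CE}
For $i>q_{0}$, we have $\tH^{i}=\tH_{c}^{i}=0$.
\end{conjecture}

Vanishing with coefficients in $\Fp$ gives vanishing with coefficients in
every $\Z/p^{r}$, and hence for the $p$-adically completed groups. If $X$ is
Hermitian then $q_{0}=\dim_{\mathbb{C}}X$, and $p$-adic geometry can be
applied to the $Y_{k}$.

\begin{thm}[\cite{Sch}, \cite{HJ}]\label{thm:SHJ}
If $X$ is Hermitian and $(G,X)$ is a connected Shimura datum of pre-abelian
type, then Conjecture \ref{conj:CE} is true.
\end{thm}

The statement for $\tH_{c}^{i}$ in the case of Hodge type is due to Scholze
\cite[Corollary IV.2.2]{Sch}, and the general statement is due to Hansen and
Johansson. After inverting $p$, Rodr\'iguez Camargo \cite{RC} treated all
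Shimura varieties. When $X$ is not Hermitian, the $Y_{k}$ are only real
manifolds and these arguments do not apply to them. The general bound is that
of Borel and Serre \cite{BS}, which gives $\tH^{i}=0$ for
$i>D-\mathrm{rank}_{\Q}G$.

\subsection{A vanishing theorem for orthogonal and quaternionic unitary
groups}\label{sub:main}

Let $F$ be a totally real field, and let $(V,h)$ be a nondegenerate space of
one of the following kinds.
\begin{itemize}
\item[(O1)] A quadratic space over $F$.
\item[(O2)] A skew-Hermitian space over a totally indefinite quaternion
division algebra $B$ with center $F$.
\item[(Sp)] A Hermitian space over a totally definite quaternion algebra $B$
with center $F$.
\end{itemize}
Put $G=\Res\Spin(V)$ in the first two cases and $G=\Res\mathrm{U}(V)$ in the
third. Then $G(\R)$ is $\prod_{v}\Spin(a_{v},b_{v})$ or
$\prod_{v}\Sp(a_{v},b_{v})$, where $v$ runs over the real places of $F$ and
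$a_{v}\geq b_{v}$. Put
\[
a=\min_{v}a_{v},\qquad b=\max_{v}b_{v}.
\]

\begin{defn}
A positive integer $m$ is \emph{in the stable range} for $V$ if one of the
following holds:
\begin{itemize}
\item $V$ is of kind (O1), $b\geq3$ and $m\leq a$;
\item $V$ is of kind (O2), $b\geq3$ and $m\leq(a-b)/2+1$;
\item $V$ is of kind (Sp), $b\geq1$ and $(m+1)(2^{m}-1)\leq a$.
\end{itemize}
\end{defn}

Our main result is as follows (see Section \ref{sub:boundary}).

\begin{thm}\label{thm:main}
Let $m$ be in the stable range for $V$. Then, for every prime $p$ and every
$\Gamma$,
\[
\tH^{i}=\tH_{c}^{i}=0\qquad(i>D-m).
\]
\end{thm}

By the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen and
the classification of classical groups, the three kinds account for all
commensurability classes of lattices in $\Spin(a,b)$ with $a\geq b\geq3$ and
in $\Sp(a,b)$ with $a\geq b\geq1$, provided that $a+b>8$. Together with
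Theorem \ref{thm:SHJ}, this settles the stable form of Conjecture
\ref{conj:CE} for each of the families $\Spin(a,b)$, $\SU(a,b)$, $\Sp(a,b)$
of fixed real rank $b$, with the one exception of $\Spin(a,1)$. That is, for
fixed $b$ and $m$, the conjecture holds in the top $m$ degrees as soon as $a$
is large.

We do not obtain the whole of Conjecture \ref{conj:CE}. For example, take a
quadratic form which has signature $(a,3)$ at one place and is definite at
the others. Then $D=3a$, the conjecture predicts vanishing above $3a/2$, and
we prove vanishing above $2a$. We prove nothing for real hyperbolic spaces.

The proof goes through the notion of an \emph{$m$-vanishing datum}, which is
defined in Section \ref{sec:data}. This is a $\Gamma$-complex whose
stabilizers already satisfy a vanishing theorem, and which receives the
low-dimensional cycles of $\Gamma\backslash G(\R)$. We prove the following
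(see Theorem \ref{thm:criterion} and Proposition \ref{prop:duality}).

\begin{thm}
If $\Gamma$ has an $m$-vanishing datum, then $\tH_{c}^{i}=0$ for $i>D-m$.
\end{thm}

In Sections \ref{sec:orth} and \ref{sec:sp} we construct such data, with
stabilizers that lead back to Theorem \ref{thm:SHJ}. The use of complexes of
frames and their stabilizers comes from Quillen's method for homological
stability (see \cite{Vo} for orthogonal groups). Ab\'ert, Bergeron,
Fr\k{a}czyk and Gaboriau \cite{ABFG} use stabilizers in the rational Tits
building to bound homology growth. Unlike those arguments, ours needs no
connectivity theorem. We subdivide a cycle finely and push its vertices to
nearby rational points, so that every simplex is close to a translate of a
face of one model simplex. This step is akin to Thurston's jiggling
\cite{Th}.

\subsection{Growth of mod $p$ homology}

Outside the middle degree, the rational Betti numbers of $Y_{k}$ grow more
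slowly than the volume, with a power saving \cite{CE09}. The corresponding
question modulo $p$ is not formal. Avramidi, Okun and Schreve \cite{AOS}
found closed aspherical manifolds whose mod $p$ homology grows linearly
outside the middle degree. For arithmetic groups, sublinear growth is known
in degrees below the $\Q$-rank \cite{ABFG}, and in degree one when the real
rank is at least two \cite{FMW}. The range in the next theorem is not limited
by the rank (see Section \ref{sub:growth}).

\begin{thm}\label{thm:growth}
Let $m$ be in the stable range for $V$ and let $i<m$. Then $\tH_{i}$ has
codimension at least $m-i$ over the mod $p$ Iwasawa algebra, and
\[
\dim H_{i}(Y_{k},\Fp)=O\bigl([\Gamma:\Gamma_{k}]^{1-1/\dim G}\bigr).
\]
\end{thm}

For instance, this bound holds in degree $i$ for the congruence quotients of
quaternionic hyperbolic $a$-space whenever $a\geq(i+2)2^{i+1}$.

\section*{Notation}

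The notation of the introduction remains in force. In Section \ref{sec:data}
the group $G$ is general, and from Section \ref{sec:orth} on it is attached
to $V$. Since $G$ is simply connected, $G(\R)$ is connected. For a profinite
set $K$, we write $C(K)$ for the space of locally constant functions
$K\to\Fp$. If $K$ is a group, it acts on $C(K)$ by left translation. For a
subgroup $\Delta$ of an arithmetic subgroup of $G(\Q)$, we write
$\overline{\Delta}$ for its closure in $G(\Q_{p})$, which is compact. A
\emph{$\Gamma$-complex} is a CW complex on which $\Gamma$ acts by permuting
the cells, in such a way that the stabilizer $\Gamma_{\sigma}$ of a cell
$\sigma$ fixes $\sigma$ pointwise. We put $V_{\R}=V\otimes_{\Q}\R$, and
similarly for other $\Q$-vector spaces.

\section{\label{sec:data}Vanishing data and the acyclicity of $\Gamma$}

\subsection{Definition of $m$-acyclic groups}

\begin{defn}
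A subgroup $\Delta$ of an arithmetic subgroup of $G(\Q)$ is
\emph{$m$-acyclic} if $H_{i}(\Delta,C(\overline{\Delta}))=0$ for all $i<m$.
\end{defn}

The condition is empty for $m\leq0$. It does not change if $G$ is replaced by
a closed subgroup containing $\Delta$.

\begin{lem}\label{lem:basic}
Let $K$ be a compact subgroup of $G(\Q_{p})$ containing $\Delta$.
\begin{enumerate}
\item $\Delta$ is $m$-acyclic if and only if $H_{i}(\Delta,C(K))=0$ for all
$i<m$.
\item If a normal subgroup $\Delta'$ of $\Delta$ is $m$-acyclic, then so is
$\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The projection $K\to\overline{\Delta}\backslash K$ has a continuous section.
Hence
$C(K)\simeq C(\overline{\Delta})\otimes C(\overline{\Delta}\backslash K)$ is
a nonempty direct sum of copies of $C(\overline{\Delta})$ as a
$\Delta$-module. This gives (1). By (1), the terms with $t<m$ vanish in the
Hochschild--Serre spectral sequence
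\[
H_{s}(\Delta/\Delta',H_{t}(\Delta',C(K)))\Rightarrow H_{s+t}(\Delta,C(K)).
\]
This gives (2).
\end{proof}

\begin{prop}\label{prop:duality}
We have $\tH_{c}^{D-i}\simeq H_{i}(\Gamma,C(\overline{\Gamma}))$. In
particular, $\Gamma$ is $m$-acyclic if and only if $\tH_{c}^{i}=0$ for all
$i>D-m$.
\end{prop}

\begin{proof}
Put $Y=\Gamma\backslash X$. This is an aspherical manifold, and it is
orientable because $G(\R)$ is connected. Since
$C(\overline{\Gamma})=\varinjlim C(\Gamma/\Gamma_{k})$, we have
$\tH_{c}^{D-i}=H_{c}^{D-i}(Y,C(\overline{\Gamma}))$. Now apply Poincar\'e
duality.
\end{proof}

\begin{cor}\label{cor:shimura}
If $(G,X)$ is as in Theorem \ref{thm:SHJ}, then every congruence subgroup of
$G(\Q)$ is $(\dim_{\mathbb{C}}X)$-acyclic.
\end{cor}

\begin{proof}
Such a group has a neat normal congruence subgroup. Combine Theorem
\ref{thm:SHJ}, Proposition \ref{prop:duality} and Lemma \ref{lem:basic} (2).
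\end{proof}

We apply this corollary to two classes of groups with noncompact real points.
The first consists of the groups of kind (O1) or (O2) whose real factors are
$\Spin(n-2,2)$ or $\Spin(n)$, with $n\geq3$. The second consists of the
special unitary groups of Hermitian spaces over a CM extension of $F$. Both
classes are of abelian type \cite[2.3.10]{De}.

\subsection{Double complexes}

Put $C=C(\overline{\Gamma})$, and let $P_{\bullet}$ be a free resolution of
$\Z$ by right $\Z[\Gamma]$-modules. For a space $T$ with an action of
$\Gamma$, let $H_{*}^{\Gamma}(T)$ be the homology of the total complex of
\[
P_{\bullet}\otimes_{\Z[\Gamma]}(S_{\bullet}(T)\otimes C),
\]
where $S_{\bullet}(T)$ is the singular chain complex. It is functorial for
equivariant continuous maps, and
$H_{i}^{\Gamma}(\mathrm{pt})=H_{i}(\Gamma,C)$. If $T\to\Gamma\backslash T$ is
a covering with group $\Gamma$, then
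$H_{i}^{\Gamma}(T)=H_{i}(\Gamma\backslash T,C)$. The two filtrations of the
double complex give spectral sequences \cite[VII.7]{Br}
\begin{align}
E_{s,t}^{2}&=H_{s}(\Gamma,H_{t}(T,\Fp)\otimes C)
 \Rightarrow H_{s+t}^{\Gamma}(T),\label{eq:ss1}\\
E_{j,t}^{1}&=\bigoplus_{\sigma}H_{t}(\Gamma_{\sigma},C)
 \Rightarrow H_{j+t}^{\Gamma}(T).\label{eq:ss2}
\end{align}
In the second, $T$ is a $\Gamma$-complex, cellular chains are used, and
$\sigma$ runs over representatives of the orbits of $j$-cells.

\begin{prop}\label{prop:onto}
If $H_{s}(\Gamma,C)=0$ for all $s<i$, then
$H_{i}^{\Gamma}(G(\R))\to H_{i}(\Gamma,C)$ is surjective.
\end{prop}

\begin{proof}
Take $T=G(\R)$ in (\ref{eq:ss1}). Left translations are homotopic to the
identity, so
\[
E_{s,t}^{2}=H_{s}(\Gamma,C)\otimes H_{t}(G(\R),\Fp).
\]
This is zero for $s<i$. Hence all differentials leaving
$E_{i,0}^{2}=H_{i}(\Gamma,C)$ vanish, and the edge map is surjective.
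\end{proof}

\subsection{Definition of vanishing data}

\begin{defn}
A \emph{test complex} is a pair $(Z,f)$. Here $Z$ is a simplicial complex on
which $\Gamma$ acts freely and simplicially with finitely many orbits of
simplices, and $f:Z\to G(\R)$ is an equivariant continuous map.
\end{defn}

\begin{defn}\label{def:datum}
An \emph{$m$-vanishing datum} for $\Gamma$ is a $\Gamma$-complex
$\mathcal{S}$ with the following properties.
\begin{enumerate}
\item The stabilizer of every $j$-cell is $(m-j)$-acyclic.
\item For every test complex $(Z,f)$ with $\dim Z<m$, there is an equivariant
continuous map $Z\to\mathcal{S}$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:criterion}
If $\Gamma$ has an $m$-vanishing datum, then $\Gamma$ is $m$-acyclic.
\end{thm}

\begin{proof}
Let $\mathcal{S}$ be such a datum. By property (1), Lemma \ref{lem:basic} (1)
and (\ref{eq:ss2}), we have
\begin{equation}
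H_{i}^{\Gamma}(\mathcal{S})=0\qquad(i<m).\label{eq:Szero}
\end{equation}
We prove $H_{i}(\Gamma,C)=0$ for $i<m$ by induction on $i$. Let
$\alpha\in H_{i}(\Gamma,C)$. By Proposition \ref{prop:onto}, $\alpha$ is the
image of a class in
$H_{i}^{\Gamma}(G(\R))=H_{i}(\Gamma\backslash G(\R),C)$. Triangulate the
manifold $\Gamma\backslash G(\R)$. That class is represented by a cycle on a
finite subcomplex of dimension at most $i$. The inverse image $Z$ of this
subcomplex in $G(\R)$ is a test complex, and $\alpha$ lies in the image of
\[
H_{i}^{\Gamma}(Z)\to H_{i}^{\Gamma}(\mathrm{pt}).
\]
By property (2), this map factors through $H_{i}^{\Gamma}(\mathcal{S})$. So
$\alpha=0$ by (\ref{eq:Szero}).
\end{proof}

\subsection{Subdivision of test complexes}

Suppose that $G(\R)$ acts linearly on a finite-dimensional normed real vector
space. We also write $\|\cdot\|$ for the operator norm.

\begin{lem}\label{lem:subdiv}
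Let $(Z,f)$ be a test complex with $\dim Z<m$, and let $\delta>0$. After an
iterated barycentric subdivision of $Z$, the following hold.
\begin{enumerate}
\item $\|f(z)^{-1}f(z')-1\|\leq\delta$ whenever the points $z,z'$ lie in a
common simplex.
\item There is a $\Gamma$-invariant map $c$ from the vertices of $Z$ to
$\{1,\dots,m\}$ which is injective on the vertices of each simplex.
\end{enumerate}
\end{lem}

\begin{proof}
The element $f(z)^{-1}f(z')$ does not change when $(z,z')$ is replaced by
$(\gamma z,\gamma z')$. So (1) follows from uniform continuity on finitely
many simplices. For (2), subdivide once more and send the barycenter of a
$j$-simplex to $j+1$.
\end{proof}

We call $c(z)$ the \emph{color} of $z$. The following estimate will be used
in both constructions. Suppose that $\|w\|\leq1$ and
$\|g^{-1}g'-1\|\leq\eta\leq1$. Then
\begin{equation}
\|g'^{-1}x-w\|\leq\eta\quad\Longrightarrow\quad\|g^{-1}x-w\|\leq3\eta.
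\label{eq:move}
\end{equation}
Indeed, $g^{-1}x-w=g^{-1}g'(g'^{-1}x-w)+(g^{-1}g'-1)w$.

\section{\label{sec:orth}The construction of a vanishing datum $\mathcal{S}$
for orthogonal groups}

In this section $V$ is of kind (O1) or (O2). We put $d=1$ in the first case
and $d=2$ in the second.

At each real place $v$, Morita equivalence gives a real quadratic space
$W_{v}$ with $V\otimes_{F,v}\R\simeq W_{v}^{d}$, such that the factor of
$G(\R)$ at $v$ is $\Spin(W_{v})$. Thus an element of $V_{\R}$ has $d$
\emph{components} in each $W_{v}$. A subspace $V'$ of $V$, taken over $B$ in
case (O2), determines the subspace $W'_{v}\subset W_{v}$ spanned by the
components of any set of generators of $V'$. This correspondence respects
nondegeneracy and orthogonal complements.

The form on $W_{v}$ matters only up to sign, and we fix a sign at each $v$.
Let $(a_{v},b_{v})$ be the signature, where $b_{v}$ is the negative index.
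For the sake of an induction, we do not require $a_{v}\geq b_{v}$ in this
section. Put $n=\dim W_{v}$, $b=\max_{v}b_{v}$, $a=n-b$, and
\[
m(V)=\left\lfloor\frac{a-(d-1)(b-2)}{d}\right\rfloor.
\]
We call $V$ \emph{admissible} if $n\geq3$, and either $b\geq3$, or $b=2$ and
no $b_{v}$ equals $1$. The goal of this section is the following.

\begin{thm}\label{thm:orth}
If $V$ is admissible, then every congruence subgroup of $G(\Q)$ is
$m(V)$-acyclic.
\end{thm}

We use induction on $b$. If $b=2$, then $X$ is Hermitian of complex dimension
at least $n-2\geq m(V)$, and Corollary \ref{cor:shimura} applies. From now on
we assume that $b\geq3$, and that the theorem holds with $b-1$ in place of
$b$. Put $m=m(V)$. We may assume that $m\geq1$. By Lemma \ref{lem:basic} (2),
it suffices to treat a neat congruence subgroup $\Gamma$.

\subsection{Definition of $\mathcal{S}$}

Put
\[
\epsilon_{v}=\begin{cases}
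0 & b_{v}\in\{0,2\}\\
1 & \text{otherwise.}
\end{cases}
\]
Let $I$ be a nonempty subset of $\{1,\dots,m\}$. We call a family
$(x_{t})_{t\in I}$ in $V_{\R}$ \emph{good} if the following holds for every
nonempty $I'\subset I$ and every $v$: the Gram matrix of the $d\cdot\#I'$
components of $(x_{t})_{t\in I'}$ in $W_{v}$ is invertible and has exactly
$\epsilon_{v}$ negative eigenvalues. This condition is open and
$G(\R)$-invariant.

\begin{defn}
$\mathcal{S}$ is the simplicial complex whose simplices are the subsets
\[
\{(t,x_{t})\mid t\in I\}\subset\{1,\dots,m\}\times V
\]
such that $(x_{t})_{t\in I}$ is good.
\end{defn}

The group $\Gamma$ acts on the second coordinate. It preserves the labels
$t$, so $\mathcal{S}$ is a $\Gamma$-complex.

\subsection{Definition of the model $(w_{t})$}\label{sub:model}

We have $dm\leq a\leq a_{v}$. So we can choose orthonormal positive vectors
$e_{1},\dots,e_{dm}$ in $W_{v}$. If $\epsilon_{v}=1$, choose also a vector
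$e_{0}$ orthogonal to them with $\langle e_{0},e_{0}\rangle=-1$. If
$\epsilon_{v}=0$, put $e_{0}=0$. Put
\[
u_{s}=e_{s}+2e_{0}\qquad(1\leq s\leq dm).
\]
The Gram matrix of any $k\geq1$ of the $u_{s}$ is
$1_{k}-4\epsilon_{v}J_{k}$, where all entries of $J_{k}$ are $1$. Its
eigenvalues are $1$, with multiplicity $k-1$, and $1-4k\epsilon_{v}$.

Let $w_{t}\in V_{\R}$ be the element whose components at each $v$ are
$u_{d(t-1)+1},\dots,u_{dt}$. Then $(w_{t})_{1\leq t\leq m}$ is good. We fix a
norm on $V_{\R}$ with $\|w_{t}\|\leq1$ for all $t$.

\subsection{Proof that $\mathcal{S}$ is an $m$-vanishing datum}

\begin{prop}\label{prop:Sstab}
The stabilizer of a $j$-simplex of $\mathcal{S}$ is $(m-j)$-acyclic.
\end{prop}

\begin{proof}
The $j+1$ vectors of the simplex span a nondegenerate subspace of $V$. Let
$U$ be its orthogonal complement, and mark the invariants of $U$ with a
prime. Then
\[
n'=n-d(j+1),\qquad b'_{v}=b_{v}-\epsilon_{v}.
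\]
By the definition of $\epsilon_{v}$, no $b'_{v}$ equals $1$, and
$b'=b-1\geq2$. Hence $a'=a-d(j+1)+1$, and
\[
a'-(d-1)(b'-2)=a-(d-1)(b-2)-dj.
\]
This shows that $m(U)=m-j$. Since $j<m$, it also shows that $a'\geq1$. So
$n'\geq3$ and $U$ is admissible. The subgroup of $\Spin(V)$ fixing the $j+1$
vectors is $\Spin(U)$. Therefore the stabilizer in $\Gamma$ is a congruence
subgroup of $\Res\Spin(U)$, and the induction hypothesis applies.
\end{proof}

\begin{prop}\label{prop:Smap}
Every test complex $(Z,f)$ with $\dim Z<m$ has an equivariant continuous map
to $\mathcal{S}$.
\end{prop}

\begin{proof}
Choose $0<\delta\leq1$ so that every family $(y_{t})_{t\in I}$ with
$\|y_{t}-w_{t}\|\leq3\delta$ is good. Subdivide $Z$ as in Lemma
\ref{lem:subdiv}. Since $V$ is dense in $V_{\R}$, we can choose for each
vertex $z$ an element $x_{z}\in V$ such that
\[
\|f(z)^{-1}x_{z}-w_{c(z)}\|\leq\delta.
\]
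We make the choice for one vertex in each orbit and put
$x_{\gamma z}=\gamma x_{z}$. This is possible because the action is free, and
it preserves the inequality because $f$ is equivariant.

Let $z_{0},\dots,z_{j}$ be the vertices of a simplex. Their colors are
distinct, and (\ref{eq:move}) gives
\[
\|f(z_{0})^{-1}x_{z_{s}}-w_{c(z_{s})}\|\leq3\delta\qquad(0\leq s\leq j).
\]
So the family $(f(z_{0})^{-1}x_{z_{s}})_{s}$, indexed by the colors, is good.
Then $(x_{z_{s}})_{s}$ is good as well. Hence $z\mapsto(c(z),x_{z})$ is an
equivariant simplicial map $Z\to\mathcal{S}$.
\end{proof}

By Propositions \ref{prop:Sstab} and \ref{prop:Smap}, $\mathcal{S}$ is an
$m$-vanishing datum. Theorem \ref{thm:criterion} now completes the induction,
and Theorem \ref{thm:orth} is proved.

\section{\label{sec:sp}The construction of a vanishing datum $\mathcal{P}$
for quaternionic unitary groups}

In this section $V$ is of kind (Sp), and $m$ is in the stable range. We
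regard $V$ as a right $B$-vector space, with
$h(x\alpha,y\beta)=\bar{\alpha}h(x,y)\beta$. At each real place $v$,
signatures are taken with respect to that one of $\pm h$ which has negative
index $b_{v}$. We now put $\epsilon_{v}=\min(b_{v},1)$. At least one
$\epsilon_{v}$ is nonzero.

Here the stabilizers of nondegenerate families of vectors are again of kind
(Sp), so the induction of Section \ref{sec:orth} never reaches a Shimura
variety. We use unitary subgroups instead. The vertices of a test complex
then have to satisfy equations as well as inequalities.

\subsection{Definition of $\mathcal{P}$}

Fix a maximal subfield $E$ of $B$. It is a CM extension of $F$. We call
$x,y\in V$ \emph{related} if $h(x,y)\in E$. This relation is symmetric and
reflexive.

\begin{defn}
Consider the $E$-subspaces $U\subset V$ with the following properties:
\begin{itemize}
\item $h(U,U)\subset E$ and $\dim_{E}U\geq m+1$;
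\item the Hermitian space $(U,h)$ over $E$ is nondegenerate, with negative
index $\epsilon_{v}$ at every $v$.
\end{itemize}
$\mathcal{P}$ is the simplicial complex whose simplices are the chains
$U_{0}\subsetneq\dots\subsetneq U_{j}$ of such subspaces.
\end{defn}

It is a $\Gamma$-complex, since $\Gamma$ preserves dimensions. Let $U$ be a
vertex. The Gram matrix of an $E$-basis of $U$ is invertible, so
$U\otimes_{E}B\to V$ is injective and $V=UB\oplus U^{\perp}$. We let $\SU(U)$
act $B$-linearly on $UB$ and trivially on $U^{\perp}$. In this way
$\Res\SU(U)$ becomes a closed subgroup of $G$.

\subsection{Definition of the model $(w_{\iota})$}

Let $\mathcal{I}$ be the set of pairs $(I,s)$, where $I$ is a nonempty subset
of $\{1,\dots,m\}$ and $0\leq s\leq m$. Put
\[
N=\#\mathcal{I}=(m+1)(2^{m}-1)\leq a.
\]
At each $v$, choose orthonormal positive vectors $e_{\iota}$
$(\iota\in\mathcal{I})$ in the quaternionic space $V\otimes_{F,v}\R$, and
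choose $e_{0}$ as in Section \ref{sub:model}. Let $w_{\iota}\in V_{\R}$ be
equal to $e_{\iota}+2e_{0}$ at each $v$. As before, any $k\geq1$ of the
$w_{\iota}$ have the real Gram matrix $1_{k}-4\epsilon_{v}J_{k}$ at $v$,
which is invertible with $\epsilon_{v}$ negative eigenvalues. We fix a norm
on $V_{\R}$ with $\|w_{\iota}\|\leq1$ for all $\iota$.

\begin{lem}\label{lem:solve}
There are constants $L\geq1$ and $0<\eta_{0}\leq1$ with the following
property. Let $g\in G(\R)$, $\mathcal{J}\subset\mathcal{I}$ and
$0<\eta\leq\eta_{0}$. Suppose that the vectors $x_{\kappa}\in V$
$(\kappa\in\mathcal{J})$ satisfy $\|g^{-1}x_{\kappa}-w_{\kappa}\|\leq\eta$.
\begin{enumerate}
\item For every $\iota\in\mathcal{I}$, there is an $x\in V$ which is related
to all the $x_{\kappa}$ and satisfies $\|g^{-1}x-w_{\iota}\|\leq L\eta$.
\item If the $x_{\kappa}$ are pairwise related and $\#\mathcal{J}\geq m+1$,
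then $\sum_{\kappa}x_{\kappa}E$ is a vertex of $\mathcal{P}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many $\mathcal{J}$ and $\iota$, so we may fix them. Put
$y_{\kappa}=g^{-1}x_{\kappa}$, and consider the $\R$-linear map
\[
\Phi:V_{\R}\to(B_{\R}/E_{\R})^{\mathcal{J}},\qquad
\Phi(y)=(h(y_{\kappa},y))_{\kappa}.
\]
Let $\Phi_{0}$ be the same map with $w_{\kappa}$ in place of $y_{\kappa}$. It
is surjective, because the Gram matrix of the $w_{\kappa}$ is invertible. It
kills $w_{\iota}$, because $h(w_{\kappa},w_{\iota})$ is real at every place.
Moreover $\|\Phi-\Phi_{0}\|=O(\eta)$, with a constant independent of $g$. So,
if $\eta_{0}$ is small, $\Phi$ has a right inverse $\Psi$ of uniformly
bounded norm. The vector
\[
y=w_{\iota}-\Psi\Phi(w_{\iota})
\]
lies in $\ker\Phi$, and $\|y-w_{\iota}\|<L\eta$ for a suitable $L$.

Since $h$ is $G(\R)$-invariant, $g\ker\Phi$ is the real span of the
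$\Q$-subspace
\[
\{x\in V\mid h(x_{\kappa},x)\in E\text{ for all }\kappa\in\mathcal{J}\}.
\]
Any element $x$ of this subspace close enough to $gy$ proves (1).

In (2), the Gram matrix of the $x_{\kappa}$ has entries in $E$. It equals the
Gram matrix of the $y_{\kappa}$, so it is within $O(\eta)$ of that of the
$w_{\kappa}$. For small $\eta_{0}$ it is therefore invertible, with
$\epsilon_{v}$ negative eigenvalues at $v$.
\end{proof}

Note that in (1) the $x_{\kappa}$ need not be related to each other. What
matters is that they approximate \emph{distinct} vectors of the model.

\subsection{Proof that $\mathcal{P}$ is an $m$-vanishing datum}

\begin{prop}\label{prop:Pstab}
The stabilizer of every simplex of $\mathcal{P}$ is $m$-acyclic.
\end{prop}

\begin{proof}
Let $U_{0}\subsetneq\dots\subsetneq U_{j}$ be a simplex, and put
$\Delta=\Gamma\cap\SU(U_{0})(F)$. We have
$U_{s}=U_{0}\oplus(U_{s}\cap U_{0}^{\perp})$, so $\Delta$ preserves every
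$U_{s}$. An element of $\Gamma$ which preserves $U_{0}$ normalizes $\Delta$.
Hence $\Delta$ is a normal subgroup of the stabilizer.

Now $\Delta$ is a congruence subgroup of $\Res\SU(U_{0})$. The symmetric
space of this group is a nonempty product of complex balls of dimension
$\dim_{E}U_{0}-1\geq m$. So $\Delta$ is $m$-acyclic by Corollary
\ref{cor:shimura}, and we conclude by Lemma \ref{lem:basic} (2).
\end{proof}

\begin{prop}\label{prop:Pmap}
Every test complex $(Z,f)$ with $\dim Z<m$ has an equivariant continuous map
to $\mathcal{P}$.
\end{prop}

\begin{proof}
Choose $\delta>0$ with $3(3L)^{N}\delta\leq\eta_{0}$, and put
$\delta_{k}=(3L)^{k}\delta$. Subdivide $Z$ as in Lemma \ref{lem:subdiv}. For
a simplex $\sigma$ of $Z$, let $c(\sigma)$ be the set of colors of its
vertices, and $g_{\sigma}$ the value of $f$ at its barycenter. Different
faces of $\sigma$ have different sets of colors.

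List the elements $(I,s)$ of $\mathcal{I}$ as $\iota_{1},\dots,\iota_{N}$, so
that $\#I$ does not decrease. We construct vectors $x_{\sigma,s}\in V$, for
all simplices $\sigma$ and all $0\leq s\leq m$, with the following
properties.
\begin{enumerate}
\item[(a)] $x_{\gamma\sigma,s}=\gamma x_{\sigma,s}$ for $\gamma\in\Gamma$.
\item[(b)] If $(c(\sigma),s)=\iota_{k}$, then
$\|g_{\sigma}^{-1}x_{\sigma,s}-w_{\iota_{k}}\|\leq\delta_{k}$.
\item[(c)] If $\tau\subset\sigma$, then $x_{\tau,t}$ and $x_{\sigma,s}$ are
related for all $s$ and $t$.
\end{enumerate}

At step $k$ we define the $x_{\sigma,s}$ with $(c(\sigma),s)=\iota_{k}$. Take
one such $\sigma$ from each orbit. Consider those $x_{\tau,t}$ with
$\tau\subset\sigma$ that were defined at earlier steps. By the choice of the
ordering, they include all the vectors attached to proper faces of $\sigma$.
Their indices $(c(\tau),t)$ are distinct. By (b) and (\ref{eq:move}),
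\[
\|g_{\sigma}^{-1}x_{\tau,t}-w_{(c(\tau),t)}\|\leq3\delta_{k-1}.
\]
Lemma \ref{lem:solve} (1) gives an $x_{\sigma,s}$ which is related to all of
them and satisfies (b), since $3L\delta_{k-1}=\delta_{k}$. We extend the
definition by (a). After step $N$, property (c) holds. Indeed, of two
different vectors occurring in (c), the one defined later is attached to
$\sigma$, and it was chosen to be related to the other.

Let $\rho=(\sigma_{0}\subsetneq\dots\subsetneq\sigma_{j})$ be a chain of
simplices of $Z$, and put
\[
U_{\rho}=\sum_{r=0}^{j}\sum_{s=0}^{m}x_{\sigma_{r},s}E.
\]
These vectors are pairwise related and have distinct indices. After applying
$g_{\sigma_{j}}^{-1}$, they are within $3\delta_{N}\leq\eta_{0}$ of the
corresponding vectors of the model. By Lemma \ref{lem:solve} (2), $U_{\rho}$
is a vertex of $\mathcal{P}$. The map $\rho\mapsto U_{\rho}$ is equivariant
and preserves inclusions. It is therefore an equivariant simplicial map from
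the second barycentric subdivision of $Z$ to $\mathcal{P}$.
\end{proof}

Propositions \ref{prop:Pstab} and \ref{prop:Pmap} say that $\mathcal{P}$ is
an $m$-vanishing datum. With Theorem \ref{thm:criterion}, this gives the
following.

\begin{thm}\label{thm:sp}
If $V$ is of kind \textup{(Sp)} and $m$ is in the stable range, then $\Gamma$
is $m$-acyclic.
\end{thm}

\section{The proofs of the main theorems}

Let $V$ be as in Section \ref{sub:main}, and let $m$ be in the stable range.
In cases (O1) and (O2), $V$ is admissible and $m\leq m(V)$. So $\Gamma$ is
$m$-acyclic in all three cases, by Theorems \ref{thm:orth} and \ref{thm:sp}.
Put $C=C(\overline{\Gamma})$.

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:boundary}

The statement for $\tH_{c}^{i}$ follows from Proposition \ref{prop:duality}.
If $Y=\Gamma\backslash X$ is compact, there is nothing more to prove.
Otherwise, let $\partial Y$ be the boundary of the Borel--Serre
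compactification \cite{BS}. Let $\nu$ be the least dimension of the unipotent
radical of a proper parabolic $\Q$-subgroup of $G$. The next lemma is
standard (compare the analysis of the boundary in \cite{CE12} and \cite{HJ}).

\begin{lem}\label{lem:boundary}
We have $H^{i}(\partial Y,C)=0$ for $i\geq D-\nu$.
\end{lem}

\begin{proof}
The covering of $\partial Y$ by its closed faces gives a spectral sequence
\[
E_{1}^{s,t}=\bigoplus_{Q}H^{t}(\Gamma\cap Q,C)
\Rightarrow H^{s+t}(\partial Y,C),
\]
where $Q$ runs over the $\Gamma$-conjugacy classes of parabolic
$\Q$-subgroups of parabolic rank $s+1$. Let $R$ be the unipotent radical of
$Q$.

We first check that $H^{u}(\Gamma\cap R,C)=0$ for $u>0$. As in the proof of
Lemma \ref{lem:basic}, this group is a direct sum of copies of
$\varinjlim_{k}H^{u}(\Gamma_{k}\cap R,\Fp)$. For $k\geq1$, the closure of
$\Gamma_{k}\cap R$ is a pro-$p$ group of dimension $\dim R$. It is a quotient
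of the pro-$p$ completion of $\Gamma_{k}\cap R$, which is torsion free of the
same dimension, so the two groups coincide. A finitely generated torsion free
nilpotent group has the same mod $p$ cohomology as its pro-$p$ completion.
Since the closures shrink to the identity, the limit is zero.

As $\Gamma$ is neat, $(\Gamma\cap Q)/(\Gamma\cap R)$ acts freely and properly
on a contractible manifold of dimension $D-(s+1)-\dim R$. Hence
$E_{1}^{s,t}=0$ for $s+t\geq D-\nu$.
\end{proof}

We claim that $\nu\geq m-1$. In the orthogonal cases, every proper parabolic
subgroup of $\Spin_{n}(\mathbb{C})$ stabilizes an isotropic subspace of some
dimension $t$ with $1\leq t\leq n/2$. Its unipotent radical then has
dimension at least
\[
t(n-2t)+t(t-1)/2.
\]
This is a concave function of $t$, with values $n-2$ and $n(n-2)/8$ at the
endpoints. Both values are at least $n-4$. Since $m\leq a\leq n-3$, we get
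$\nu\geq m-1$. In case (Sp), put $n=\dim_{B}V$. The corresponding function
for $\Sp_{2n}(\mathbb{C})$ is $2t(n-t)+t(t+1)/2$, with $1\leq t\leq n$. It is
at least $n$, and $n\geq m$. This proves the claim.

If $i>D-m$, then $i\geq D-\nu$. So the outer terms of the exact sequence
\[
\tH_{c}^{i}\to\tH^{i}\to H^{i}(\partial Y,C)
\]
vanish. This proves Theorem \ref{thm:main}.\qed

\subsection{Proof of Theorem \ref{thm:growth}}\label{sub:growth}

We use the duality argument of Calegari and Emerton \cite{CE12}. Replacing
$\Gamma$ by some $\Gamma_{k}$, we may assume that $\overline{\Gamma}$ is a
uniform pro-$p$ group. Put $\Lambda=\Fp[[\overline{\Gamma}]]$. The
\emph{codimension} of a finitely generated $\Lambda$-module $A$ is the least
$s$ with $\mathrm{Ext}_{\Lambda}^{s}(A,\Lambda)\neq0$. The ring $\Lambda$ is
Auslander regular \cite{Ve}. Hence $\mathrm{Ext}_{\Lambda}^{s}(A,\Lambda)$
has codimension at least $s$, and the modules of codimension at least $s$ are
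closed under subquotients and extensions.

By \cite{BS}, we may take $P_{\bullet}$ to be a bounded complex of finitely
generated free modules. Put
\[
A_{\bullet}=P_{\bullet}\otimes_{\Z[\Gamma]}\Lambda,\qquad
A^{\bullet}=\mathrm{Hom}_{\Lambda}(A_{\bullet},\Lambda).
\]
Then $H_{i}(A_{\bullet})=\tH_{i}$. The Pontryagin dual of $A^{\bullet}$ is
$P_{\bullet}\otimes_{\Z[\Gamma]}C$. Since $\Gamma$ is $m$-acyclic, it follows
that $H^{j}(A^{\bullet})=0$ for $j<m$. In the spectral sequence
\[
\mathrm{Ext}_{\Lambda}^{s}(H^{j}(A^{\bullet}),\Lambda)\Rightarrow\tH_{j-s},
\]
only terms with $s\geq m-i$ therefore contribute to $\tH_{i}$. So $\tH_{i}$
has codimension at least $m-i$.

In particular, $\tH_{i}$ has rank zero over $\Lambda$ for $i<m$. Bergeron,
Linnell, L\"uck and Sauer \cite{BLLS} prove, for a $p$-adic analytic tower
over any finite complex, that
\[
\dim H_{i}(Y_{k},\Fp)=(\mathrm{rank}_{\Lambda}\tH_{i})\,[\Gamma:\Gamma_{k}]
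+O\bigl([\Gamma:\Gamma_{k}]^{1-1/\dim\overline{\Gamma}}\bigr).
\]
By strong approximation, $\dim\overline{\Gamma}=\dim G$. This proves Theorem
\ref{thm:growth}.\qed

\end{document}
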